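\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=2.5cm]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cT}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\ep}{\varepsilon}
\newcommand{\pd}{\partial}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\newcommand{\step}[1]{\smallskip\noindent\textit{#1}\quad}
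\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*}

\begin{document}

\title[A local Grad theorem in a solid torus]{A local Grad theorem for\\ stationary Euler flows in a solid torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an analytic axisymmetric stationary Euler flow in a solid torus of $\RR^3$ near which nested invariant tori force axial symmetry. Every nearby analytic stationary flow with a nearby flux function is axisymmetric. No boundary condition is imposed, and neither the Bernoulli function nor the rotational transform is prescribed. Thus Grad's conjecture, recently shown to be false in general, is true on a nonempty open set of toroidal equilibria. The reference flow is a bent Bessel profile whose direction makes more than half a turn, so that every Fourier mode is resonant on some invariant torus. The proof combines an energy estimate near the magnetic axis with an estimate whose exponential weight bends at the resonances.
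\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the symmetry of solutions to the stationary Euler equations
\begin{equation}\label{eq:euler}
 (u\cdot\nabla)u+\nabla p=0,\qquad \Div u=0
\end{equation}
in a solid torus of $\RR^3$. The Bernoulli function $B=p+\frac12|u|^2$ satisfies $u\times\curl u=\nabla B$, so \eqref{eq:euler} also describes a magnetohydrostatic equilibrium with magnetic field $u$ and plasma pressure $-B$. A \emph{flux function} of $u$ is a first integral whose only critical set is a nondegenerate closed curve, the \emph{magnetic axis}, surrounded by nested toroidal level sets.

The smooth compactly supported flows of Gavrilov~\cite{Gavrilov} and of Constantin, La and Vicol~\cite{CLV} are axisymmetric and satisfy $u\cdot\nabla p=0$. Enciso and Fern\'andez~\cite{EF} removed the second property by bending a radial profile into a thin ring, but their flows are axisymmetric too. One would like to know to what extent this symmetry is imposed by the equations.

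Grad~\cite{Grad67,Grad85} predicted that nested invariant tori impose it. In the formulation of Constantin, Drivas and Ginsberg~\cite{CDG}, his conjecture says that a non-isolated smooth equilibrium with nested pressure surfaces, whose field does not vanish off the magnetic axis, has axial, helical or plane-reflection symmetry. His reason was that each torus of closed streamlines carries solvability conditions~\cite{Newcomb59,Hamada}, and that such tori are dense if the rotational transform varies.

The conjecture was disproved this year. Following earlier examples with a reflection symmetry~\cite{Lortz,DEG}, counterexamples in solid tori were given by G\'omez-Serrano, Liehr and Taylor~\cite{GSLT}, by Landreman~\cite{Landreman}, and, in every knot type, by Enciso, Pe\~nafiel-Tom\'as and Peralta-Salas~\cite{EPP}. See also~\cite{NWW} for periodic slabs. Some of these are deformations of axisymmetric equilibria, and some have nonconstant transform. This leaves open whether there is any toroidal equilibrium near which Grad's prediction is correct. We show that there is.

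\begin{theorem}\label{thm:main}
There exist a solid torus of revolution $\cT\subset\RR^3$, an axisymmetric solution $u_*$ of \eqref{eq:euler} in $\cT$ without zeros and with nonconstant Bernoulli function, a flux function $S_*$ of $u_*$, a neighborhood $\cO\subset\CC^3$ of $\cT$ on which $u_*$ and $S_*$ are holomorphic, and $\delta>0$ with the following property. If $u$ solves \eqref{eq:euler} in $\cT$, $u\cdot\nabla S=0$, and $u$ and $S$ extend holomorphically to $\cO$ with
\begin{equation}\label{eq:close}
 \sup_{\cO}\big(|u-u_*|+|S-S_*|\big)<\delta,
\end{equation}
then $u$ is axisymmetric.
\end{theorem}

Nothing is required on $\pd\cT$. The plasma domain may be any sublevel set of $S$ contained in $\cT$, and its shape is not prescribed. No discrete symmetry of $u$ is assumed, and the axis of revolution is found in the proof. The flow $u_*$ is not isolated, since it belongs to a family parametrized by the aspect ratio. Theorem~\ref{thm:precise} gives a more precise statement.

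The earlier rigidity theorems that we know of have an additional hypothesis. It is a symmetric boundary in~\cite{CDG}, the identity $u\cdot\nabla p=0$ in the theorem of Peralta-Salas and Slobodeanu~\cite{PSS}, and quasisymmetry in~\cite{DZW,QS1,QS2}. Pfefferl\'e, Noakes and Zhou~\cite{PNZ} showed that resonant surfaces of a slab are rigid under large classes of ideal deformations. To our knowledge, Theorem~\ref{thm:main} is the first result in which nested tori alone force axial symmetry. It is an analogue of the local Birkhoff theorems for billiards~\cite{ADK,KS}, where rational caustics play the role of the resonant tori.

The theorem has two restrictions. First, closeness is measured in an analytic norm, and $\cO$ is wide in the angular directions. We do not prove a $C^k$ version, and in particular we do not decide the symmetry question for compactly supported flows. Second, $u_*$ is strongly sheared. It is a reversed-field pinch in which the poloidal component also reverses, on a torus where $\nabla B=0$. Our method gives no information near a weakly sheared tokamak.

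\subsection{Strategy of the proof}
The flow $u_*$ is obtained by giving a small curvature $\ep$ to a columnar flow. As in~\cite{EF}, the translation mode imposes one compatibility condition (Section~\ref{sec:ref}). If $u$ is a nearby flow and $K$ is a Killing field, then $[K,u]$ solves a homogeneous linear system (Section~\ref{sec:system}). We show that this solution vanishes when $K$ generates the rotations about a principal axis of inertia of an invariant solid torus.

\subsubsection*{First idea: Resonances replace the boundary condition}
For the columnar flow, the system splits into ordinary differential equations, one for each Fourier mode $k$. Each of them is singular on the tori where $k$ is orthogonal to the frequency vector of the flow, and our profile has such a torus for every $k$. Regularity there eliminates the solution that grows outwards, which is the one that a boundary condition would normally fix.

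Curvature couples the modes, and the solutions grow exponentially in $|k|$, so this observation is not stable by itself. We allow the mode $k$ to grow only beyond one of its resonances. The resonance cannot be chosen continuously in the direction of $k$, but the resulting weight can be made Lipschitz in $k$. Multiplication by analytic coefficients is then bounded. Since our estimate loses no derivatives (Proposition~\ref{prop:model}), the coupling can be absorbed. Analytic weights that depend on the radius are also used, for existence, in~\cite{GSLT}.

\subsubsection*{Second idea: Coercivity near the axis}
The shear degenerates on the magnetic axis, and the mode analysis with it. There we use the energy principle~\cite{BFKK}. After subtracting a multiple of the helicity, as in~\cite{Woltjer}, its integrand becomes pointwise positive (Section~\ref{sec:core}).

\subsubsection*{The long waves}
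These two estimates control everything except slow displacements of the whole tube. Euclidean motions give five such solutions. A further one with nonzero toroidal frequency would give seven, together with its conjugate. Letting $\ep\to0$, we would obtain a displacement of the straight column that is cubic in the axial variable, and this violates the resonance condition (Lemma~\ref{lem:long}).

\section{The reference flow}\label{sec:ref}

We use coordinates $(x,y,z)\in\RR^2\times(\RR/2\pi\ep^{-1}\ZZ)$, related to the Cartesian ones by
\[
 (X_1,X_2,X_3)=\big((\ep^{-1}+x)\cos\ep z,\ (\ep^{-1}+x)\sin\ep z,\ y\big).
\]
The metric is $dx^2+dy^2+H^2dz^2$ with $H=1+\ep x$. Let $(r,\theta)$ be polar coordinates in the $(x,y)$ plane and $\cT=\{r\le6\}$. If $\psi(x,y)$ solves the Grad--Shafranov equation
\begin{equation}\label{eq:GS}
 \Delta\psi-\ep H^{-1}\psi_x+\psi=\beta_\ep H^2
\end{equation}
for a constant $\beta_\ep$, then
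\begin{equation}\label{eq:ustar}
 u_*=H^{-1}(\psi_y\pd_x-\psi_x\pd_y)+H^{-2}\psi\,\pd_z
\end{equation}
solves \eqref{eq:euler} with $B=\beta_\ep\psi$.

\subsection{The Bessel profile}
Let $r_1=3.83\ldots$ be the first positive zero of the Bessel function $J_1$, and set
\[
 \beta=-\tfrac14J_0(r_1)\in(0,\tfrac14),\qquad \Omega=J_1(r)/r,\qquad W=\beta+J_0(r).
\]
For $\ep=0$, the function $\psi=W$ solves \eqref{eq:GS} with constant $\beta$ and gives the flow $\Omega\pd_\theta+W\pd_z$. We call it \emph{the column}. It is Lundquist's field~\cite{Lundquist} plus a uniform axial flow. Its shear and its Suydam parameter (with the sign reversed) are
\[
 T=r(\Omega'W-\Omega W')=J_1^2-J_2W,\qquad \mu=\frac{2\beta J_1^3}{rT^2}.
\]

\begin{lemma}\label{lem:profile}
On $(0,6]$, $J_1$ vanishes only at $r_1$, $W$ vanishes only at two points $r_-\in(2,r_1)$ and $r_+\in(r_1,6)$, and $T>0$. Moreover, $\mu<1$ on $[r_-,r_+]$.
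\end{lemma}

\begin{proof}
The function $W$ decreases on $(0,r_1)$ and increases on $(r_1,6]$. It equals $-3\beta$ at $r_1$ and $\beta$ at the zeros $2.40\ldots$ and $5.52\ldots$ of $J_0$. The recurrence relations give
\[
 (r^2T)'=r^2J_1(2\Omega-\beta),
\]
and $\Omega$ decreases from $1/2$ to $0$ on $[0,r_1]$. Hence $r^2T$ first increases and then decreases on $(0,r_1)$, and it increases on $(r_1,6]$. Since $T(r_1)=12\beta^2$, it follows that $T>0$.

As $J_0^2+J_1^2$ is decreasing, $T(r_-)=J_1(r_-)^2\ge15\beta^2$. Thus $r^2T\ge12\beta^2$ on $[r_-,r_1]$. On this interval $T\ge J_1^2$, so $\mu\le2\beta(r^2T)^{-1/2}<1$. Beyond $r_1$ we have $\mu<0$.
\end{proof}

\subsection{Bending the column}
For the bent flow to have a flux function, the critical circle $r=r_1$ of $W$ must persist as a curve of critical points. This is an overdetermined problem. To avoid a loss of derivatives we encode the moving boundary in the unknown, a device related to those of~\cite{FMW,EFRS}.

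\begin{proposition}\label{prop:ref}
Fix $r_a\in(0,1)$ and $L>0$. There is $\rho_0>0$ such that, for small $\ep$, \eqref{eq:GS} has a solution $\psi$, even in $y$, with $\beta_\ep=\beta+O(\ep)$ and the following properties.
\begin{enumerate}
\item $\psi$ is holomorphic, and $\psi=W+O(\ep)$, on a complex neighborhood of the disk $r\le6$ and on $\{\dist(r,[r_a/2,6])<\rho_0,\ |\im\theta|<L+4\}$.
\item $\nabla\psi$ vanishes at the origin and on a closed curve $O(\ep)$-close to $r=r_1$.
\end{enumerate}
\end{proposition}

\begin{proof}
\step{The overdetermined problem.}
Let $\mathcal W$ be the space of $C^{2,\alpha}$ functions on the disk $r\le r_1$ that are even in $y$, vanish on the boundary, and have zero gradient at the origin. Take a smooth radial cutoff $\vartheta$ equal to $0$ for $r\le2$ and to $1$ for $r\ge3$. For $v\in\mathcal W$ and $\beta'\in\RR$, define a map $\Xi$ and a function $\psi$ on its image by
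\[
 \Xi(r,\theta)=(r+\ep\vartheta v/J_1,\theta),\qquad \psi\circ\Xi=\beta'+J_0+\ep(1-\vartheta)v.
\]
Then $\psi$ is constant and $\nabla\psi=0$ on the boundary of the image. Near $r_1$ we have $v/J_1\in C^{1,\alpha}$ and $J_1\nabla^2(v/J_1)\in C^\alpha$, and the second derivatives of $\Xi$ enter $\nabla^2\psi$ linearly and multiplied by $J_1$. Therefore
\[
 G(v,\beta',\ep)=\ep^{-1}\big(\Delta\psi-\ep H^{-1}\psi_x+\psi-\beta'H^2\big)\circ\Xi
\]
is analytic with values in the even $C^\alpha$ functions, and
\[
 G(v,\beta',0)=(\Delta+1)v+(J_1-2\beta'r)\cos\theta.
\]
The even Dirichlet kernel of $\Delta+1$ is spanned by $J_1\cos\theta$, which is not in $\mathcal W$. Moreover,
\[
 \int_0^{r_1}rJ_1^2\,dr=\tfrac12r_1^2J_0(r_1)^2,\qquad \int_0^{r_1}r^2J_1\,dr=-r_1^2J_0(r_1).
\]
Hence $G(\cdot,\cdot,0)$ is an invertible affine map, and its zero has $\beta'=\beta$. The implicit function theorem gives a solution $(v_\ep,\beta_\ep)$ that is analytic in $\ep$.

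\step{Holomorphic extension.}
The coefficient of $\ep^l$ in $\ep v_\ep$ contains only angular modes $|m|\le l$. This follows by induction, because the equation is rotationally invariant apart from the factors $\ep x$ and $\ep\pd_x$. Thus the Cauchy data of $\psi-W$ on $r=1$ are holomorphic and $O(\ep)$ on any fixed strip in $\theta$, provided that $\ep$ is small.

The function $\psi-W$ solves a linear equation with principal part $(r\pd_r)^2+\pd_\theta^2$ and source $O(\ep)$. The linear Cauchy--Kovalevskaya theorem in the scale of strips~\cite{Treves} extends it to complex $r$, at a cost $C|\log r|$ in the width of the strip. Starting from a wide enough strip, and using interior analyticity near the origin, we obtain (i). The extension coincides with $\psi$ on the image of $\Xi$, which gives (ii).
\end{proof}

Let $\psi_1$ be the value of $\psi$ on the critical curve. The function $\psi-\psi_1$ has a double zero along this curve and along its complexification. Thus
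\[
 S_*=\mp(\psi-\psi_1)^{1/2},
\]
taken negative inside the curve and positive outside, is holomorphic on the sets in (i), after reducing $\rho_0$. It is a flux function of $u_*$. By Lemma~\ref{lem:profile}, $u_*$ has no zeros. We let $\cO$ be the union of a thin complex neighborhood of $\cT$ and the set
\[
 \{\dist(r,[r_a/2,6])<\rho_0/2,\ |\im\theta|<L+3,\ |\im z|<L+3\}.
\]
A pair $(u,S)$ as in Theorem~\ref{thm:main} is called \emph{admissible}.

\begin{remark}\label{rem:order}
The number $L$ is an absolute constant, fixed in Section~\ref{sec:weight}. The other constants are chosen in the order
\[
 r_b,\quad C_0,\quad r_a<r_b/4,\quad j_0,\quad n_0,\quad \ep,\quad\delta.
\]
We always take $\ep$ small in terms of the preceding constants, and $\delta$ small in terms of $\ep$. Constants denoted by $C$ do not depend on $\ep$ or $\delta$. Integrals over the angles are normalized to be averages.
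\end{remark}

\section{The linear system for the Killing modes}\label{sec:system}

In this section we straighten the streamlines of an admissible flow and write the equations for its derivative along a Killing field. What matters is the form of the system: its coefficients never multiply a derivative of the unknown that cannot be estimated.

\subsection{Flux coordinates}
Put $I=[r_a,r_+]$. We use coordinates $(s,\theta,\zeta)$, with $s$ a function of $S$, in which
\begin{equation}\label{eq:flux}
 u=h^{-1}D,\qquad D=\omega^1(s)\pd_\theta+\omega^2(s)\pd_\zeta,\qquad \sqrt g=a(s)h.
\end{equation}
Here $g$ is the Euclidean metric, and the indices $i=1,2$ refer to $\theta,\zeta$. For the column one has $s=r$, $h=s$, $a=1$ and $\omega=(J_1,sW)$.

\begin{lemma}\label{lem:coord}
\begin{enumerate}
\item The flow $u_*$ has coordinates \eqref{eq:flux} for $0<s\le r_+$, with $\zeta=z$ and $\omega=(J_1,sW)$ on $I$. The change $(r,\theta)\mapsto(s,\theta)$ is smooth up to $s=0$. It differs from the identity by $O(\ep)$, and $a$, $h/s$ and $\omega/s$ differ from their values for the column by $O(\ep)$, in each $C^k$ norm.
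\item An admissible pair has coordinates \eqref{eq:flux} with $\omega=(J_1,sW)$ on $I$. As $\delta\to0$, they are defined on any fixed shell $0<s_1\le s\le r_+$, and they converge there smoothly, together with $\omega$, $a$ and $h$, to those of $u_*$.
\item Both comparisons hold holomorphically for $s$ near $I$ and $|\im\theta|,|\im\zeta|<L+2$.
\item For an admissible pair, $dB\wedge dS=0$ and $\curl u\cdot\nabla S=0$ in $\cT$.
\end{enumerate}
\end{lemma}

\begin{proof}
Label the level curves of $S_*$ and choose their angle so that $H^{-1}dx\wedge dy=s\,ds\wedge d\theta$. Then $\iota_{u_*}\vol=d\psi\wedge dz+\psi H^{-1}dx\wedge dy$ has coefficients that depend only on $s$, which is \eqref{eq:flux}. The maximum of $\psi$ at the origin is nondegenerate, so this change is smooth in polar coordinates. Since $T>0$, an $O(\ep)$ relabelling makes the direction of the flow equal to that of $(J_1,sW)$ for $s$ near $I$. We cut off the relabelling in $[r_a/2,r_a]$ and put the remaining scalar factor into $a$.

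For an admissible pair, start from these coordinates and replace $s$ by $S_*^{-1}\circ S$, regarding $S_*$ as a function of $s$. Then $\iota_u\vol=ds\wedge\alpha$, where the tangential form $\alpha$ is closed on each torus. Write $\alpha=\tilde\omega^2d\theta-\tilde\omega^1d\zeta+d\nu$ on each torus, with $\tilde\omega=\tilde\omega(s)$ and $\nu$ of mean zero. The new angles
\[
 (\theta,\zeta)+\nu\,|\tilde\omega|^{-2}(\tilde\omega^2,-\tilde\omega^1)
\]
remove the term $d\nu$. Finally we relabel as before. Near $I$ all these operations are holomorphic and close to the identity.

As $T>0$, the streamlines are dense on a dense set of tori with $s\in I$. Hence $B=B(s)$ there. This function is analytic and nonconstant, and $\curl u\cdot\nabla B=0$. This gives (iv) in the shell, and then in $\cT$ by analyticity.
\end{proof}

\subsection{The system}
By (iv), $du^\flat=ds\wedge\sigma$ with $\sigma=\sigma_1d\theta+\sigma_2d\zeta$. The form $du^\flat$ is invariant under $u$, so $\mathcal L_u\sigma=c\,ds$, where $c=\sigma_i\pd_su^i$. Given a Killing field $K$, define
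\[
 w=[K,u],\qquad \chi=u\cdot K,\qquad \xi_1=\pd_\theta\chi,\quad \xi_2=\pd_\zeta\chi,\qquad \eta=a\,Ks.
\]
We call $V=(\xi_1,\xi_2,\eta,D\eta)$ the \emph{mode of $K$}. Cartan's formula and $us=0$ give
\begin{equation}\label{eq:cartan}
 w^\flat=d\chi+(Ks)\sigma-\gamma\,ds,\qquad \gamma=\sigma(K),\qquad w^s=-u(Ks).
\end{equation}
In particular,
\begin{equation}\label{eq:wV}
 w_i=\xi_i+\sigma_i\eta/a,\qquad \sqrt g\,w^s=-D\eta.
\end{equation}
These three components determine $w$. Hence there are coefficient vectors $A_0,\dots,A_3$, which depend only on the flow, such that
\[
 A_0\cdot V=w_s,\qquad A_i\cdot V=\sqrt g\,w^i\quad(i=1,2),\qquad A_3\cdot V=h\big(c\eta/a-\sigma(w)\big).
\]
We write $\av{\cdot}$ for the average in $\theta$.

\begin{lemma}
The mode of a Killing field satisfies
\begin{align}
 &\omega^i\pd_s\xi_i=D(A_0\cdot V)+A_3\cdot V,\label{eq:E1}\\
 &\pd_\theta Y^1+\pd_\zeta Y^2=0,\quad \av{Y^2}=0,\qquad\text{where }Y^i=\pd_s(\omega^i\eta)-A_i\cdot V,\label{eq:E2}\\
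 &\pd_\zeta\xi_1=\pd_\theta\xi_2,\quad\av{\xi_1}=0.\label{eq:E3}
\end{align}
\end{lemma}

\begin{proof}
We have $u\gamma=(\mathcal L_u\sigma)(K)+\sigma([u,K])=c\,Ks-\sigma(w)$, that is, $D\gamma=A_3\cdot V$. Applying $D$ to $\pd_s\chi=w_s+\gamma$ gives \eqref{eq:E1}. The form $\mathcal A=\iota_K\iota_u\vol$ has tangential part $\eta(\omega^2d\theta-\omega^1d\zeta)$ and satisfies $d\mathcal A=\iota_w\vol$. Thus $Y^2=\pd_\theta\mathcal A_s$ and $Y^1=-\pd_\zeta\mathcal A_s$, which gives \eqref{eq:E2}. Equation \eqref{eq:E3} is immediate.
\end{proof}

For any solution of \eqref{eq:E1}--\eqref{eq:E3}, we define $w$ by \eqref{eq:wV}.

\section{Estimates near the magnetic axis}\label{sec:core}

We now bound a solution in the core $\cT_b=\{s\le r_b\}$ by its trace on the boundary. The first lemma applies to all admissible flows. The second applies only to $u_*$ and to slowly varying solutions, but it gives a bound on a single cross-section. In both, $r_b$ is a small absolute constant, and $C_0$ does not depend on $r_a$. We put
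\[
 \|V\|_*^2=\int_{\{r_a<s<r_b\}}s^3|V|^2\,ds\,d\theta\,d\zeta.
\]

\begin{lemma}\label{lem:core}
If $V$ is the mode of a Killing field $K$ for an admissible pair, then
\[
 \|w\|_{L^2(\cT_b)}+\|KS\|_{L^2(\cT_b)}+\|V\|_*\le C_0\|V(r_b)\|_{H^1}.
\]
\end{lemma}

\begin{proof}
Composing $S$ with a fixed function, we may assume that it is close to $W$ near the axis.

\step{Subtracting the helicity.}
Near the axis, $(S_x,S_y,z)$ are coordinates. Since $u\cdot\nabla S=0$ and $u^z\ne0$, the curve $S_x=S_y=0$ is critical for $S$. Both $u$ and $\curl u$ are tangent to it, and they commute. Hence $\curl u=\lambda u$ on this curve for a constant $\lambda$. The two-form
\[
 \Theta=du^\flat-\lambda\,\iota_u\vol
\]
vanishes on the curve, is invariant under $u$, and satisfies $\iota_u\Theta=-dB$.

By Hadamard's lemma, a smooth one-form $\nu$ with $dS\wedge\nu=0$ is a smooth multiple of $dS$. In particular $dB=B_SdS$. By the same lemma, $\Theta(\pd_x,\pd_y)=S_x\tilde\sigma(\pd_y)-S_y\tilde\sigma(\pd_x)$ for smooth functions $\tilde\sigma(\pd_x)$ and $\tilde\sigma(\pd_y)$. Setting $\tilde\sigma(u)=B_S$, we obtain a smooth one-form $\tilde\sigma$ and a smooth function $\tilde c$ with
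\[
 \Theta=dS\wedge\tilde\sigma,\qquad \mathcal L_u\tilde\sigma=\tilde c\,dS.
\]
These divisions are given by integral formulas, so $\tilde\sigma$ and $\tilde c$ are uniformly close to their values for the column.

For the column, $du^\flat=\iota_u\vol-\beta\,dx\wedge dy$ and $\lambda=1/(1+\beta)$. With $\lambda'=1-\lambda$, we find
\[
 \Theta=\lambda'\big((J_0-1)\,dx\wedge dy+dW\wedge dz\big),\qquad \tilde\sigma=\lambda'\big(dz+O(r^2)\,d\theta\big),
\]
up to a $z$-independent multiple of $dW$ in $\tilde\sigma$. So $\tilde c=|\tilde\sigma|=\lambda'\in(0,1)$ on the axis. Therefore, if $r_b$ is small, $\tilde c-|\tilde\sigma|^2$ has an absolute positive lower bound on $\cT_b$ for every admissible pair.

\step{The energy identity.}
Let $\tilde\eta=KS$, $\tilde\gamma=\tilde\sigma(K)$ and $\mathcal A=\iota_K\iota_u\vol$. As in Section~\ref{sec:system},
\[
 w^\flat=d\chi+\lambda\mathcal A+\tilde\eta\tilde\sigma-\tilde\gamma\,dS,\qquad
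 w\cdot\nabla S=-u\tilde\eta,\qquad u\tilde\gamma=\tilde c\tilde\eta-\tilde\sigma(w).
\]
We evaluate the first identity on $w$ and integrate by parts, using that $u$ is tangent to $\pd\cT_b$:
\begin{equation}\label{eq:energy}
 \int_{\cT_b}\big(|w|^2-2\tilde\eta\tilde\sigma(w)+\tilde c\tilde\eta^2\big)
 =\lambda\int_{\cT_b}\mathcal A\wedge d\mathcal A+\int_{\{s=r_b\}}\eta\,\omega^i\xi_i\,d\theta\,d\zeta.
\end{equation}
The left side controls $\|w\|_{L^2}^2+\|\tilde\eta\|_{L^2}^2$ with an absolute constant.

Write $\mathcal A=\mathcal A_0+\mathcal E$, where $\mathcal A_0$ has zero tangential trace and $\|\mathcal E\|_{H^1}\le C(r_b)\|\eta(r_b)\|_{H^1}$. Extend $\mathcal A_0$ by zero. The form $\mathcal A_1=\int_{-\infty}^x\iota_{\pd_x}d\mathcal A_0$ has the same differential as $\mathcal A_0$, and its $L^2$ norm on $\cT_b$ is at most $Cr_b\|d\mathcal A_0\|_{L^2}$. Hence
\[
 \int\mathcal A\wedge d\mathcal A=\int(\mathcal A_1+2\mathcal E)\wedge d\mathcal A_0+\int\mathcal E\wedge d\mathcal E
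\]
is bounded in absolute value by $Cr_b\|w\|_{L^2}^2+C(r_b)\|\eta(r_b)\|_{H^1}^2$, with $C$ absolute. For small $r_b$, \eqref{eq:energy} gives the bound for $w$ and $\tilde\eta$. Finally, $s|V|\le C(|w|+|\tilde\eta|)$ for $r_a\le s\le r_b$, with $C$ absolute.
\end{proof}

A \emph{slow solution} is a finite sum $U$ of solutions $e^{in\zeta}V_n(s,\theta)$ to the system of $u_*$ on $0<s\le r_+$, with $|n|\le r_b$ and $w\in L^2(\cT_b)$. We denote its restriction to $\zeta=0$ by $V$, and we put $\|U\|_c=\|w\|+\|\eta\|$, where the norm is that of $L^2(s\,ds\,d\theta)$ on $\{s<r_b,\ \zeta=0\}$.

\begin{lemma}\label{lem:section}
If $U$ is a slow solution, $|n|\le r_b$ and $U'=(\pd_\zeta-in)U$, then
\[
 \|U\|_c+\|V\|_*\le C_0\|V(r_b)\|_{L^2}+C\|U'\|_c.
\]
\end{lemma}

\begin{proof}
Up to relative errors $O(r_b+\ep)$, in the core we have $\omega^1=s/2$, $h=\sigma_1=s$ and $a=1$, and the frame $(\pd_s,s^{-1}\pd_\theta,\pd_\zeta)$ is orthonormal. Also, $\sigma_2$, $c$ and $(\omega^2/\omega^1)'$ are $O(r_b+\ep)$, and $\omega^2$ is comparable to $s$. Here $\ep$ is so small that the $O(\ep)$ terms are less than $r_b$.

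The norm $\|U\|_c$ is finite. Indeed, in each term of $U$, the angular modes $m\ne0$ of $\eta$ are controlled by $D\eta=-\sqrt g\,w^s$. The mean of $\eta$ is then controlled by $\av{\xi_1}=0$ and \eqref{eq:wV}.

Let $E$ denote any function with $\|E\|\le Cr_b\|U\|_c+C\|U'\|_c$, where $C$ is absolute. For instance, $\pd_\zeta w=E$ and $\pd_\zeta\eta=E$. Put
\[
 \alpha=w_1/s,\qquad P=D\eta=-s(w^s+E),\qquad Z=\xi_1+(\omega^2/\omega^1)\xi_2.
\]
Equations \eqref{eq:E1} and \eqref{eq:E2} give
\begin{equation}\label{eq:PZ}
 \pd_sP=\pd_\theta(\alpha+E)+E,\qquad \pd_sZ=\pd_\theta(w^s+E)-2\alpha+E.
\end{equation}

Consider first an angular mode $m\ne0$. Then $\eta_m=2P_m/(ims)+E_m$. By \eqref{eq:E3}, $\xi_{2,m}=sE_m$, so $Z_m=s(\alpha_m-\eta_m+E_m)$. Substituting in \eqref{eq:PZ}, we obtain
\[
 s\pd_s\begin{pmatrix}P_m\\Z_m\end{pmatrix}
 =\begin{pmatrix}2&im\\-im+4i/m&-2\end{pmatrix}\begin{pmatrix}P_m\\Z_m\end{pmatrix}+|m|sE_m.
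\]
The matrix has eigenvalues $\pm m$ and uniformly bounded spectral projections, and the solution belongs to $L^2(ds/s)$. We integrate the component with eigenvalue $|m|$ from $s=r_b$, and the other one from $s=0$. Young's inequality in the variable $\log s$ gives
\[
 \|P_m/s\|+\|Z_m/s\|\le C|V_m(r_b)|+C\|E_m\|.
\]
This bounds $w_m$ and $\eta_m$ in the same way.

For $m=0$, \eqref{eq:E2} gives $\omega^2\av\eta=\int_0^s\av{\sqrt g\,w^2}\,ds'$, where $w^2$ is the $\zeta$-component. There is no constant of integration because $\eta\in L^2$. Thus $\av\eta=E$. It follows that $\av{w^s}=E$, that $\av\alpha=E$ by \eqref{eq:E3}, and that $\pd_s\av Z=E$. Since $\av Z=(\omega^2/\omega^1)\av{\xi_2}$, integration from $r_b$ gives $\|\av{\xi_2}\|\le C|V_0(r_b)|+\|E\|$.

We sum over $m$ and absorb the term $Cr_b\|U\|_c$. The bound for $\|V\|_*$ follows from $|V|\le C(|w|+|\eta|)$.
\end{proof}

We now fix $r_b$ and $C_0$ so that both lemmas hold, and we put $\tau=1/(2C_0)$.

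\section{A weighted estimate across the resonances}\label{sec:weight}

This section treats the system of the column on $(r_a,r_+]$, one Fourier mode at a time. The estimate will be uniform in $k=(m,n)\in\ZZ\times\RR$.

\subsection{The mode equations}
Let $\hat k=k/|k|$, with $\hat k=(0,1)$ if $k=0$, and put $N=1+|k|$ and
\begin{gather*}
 \varphi=J_1\hat k_1+sW\hat k_2,\qquad F=|k|\varphi,\\
 b=J_0\hat k_1-sJ_1\hat k_2,\qquad \kappa=\hat k_1^2/s+s\hat k_2^2,\qquad e=-2J_0J_1.
\end{gather*}
By \eqref{eq:E3}, the $k$-th Fourier coefficient of a solution has the form $V=(\hat k\xi,\eta,iF\eta)$. The column has $\sigma=(sJ_0,-J_1)$ and $c=\sigma_1\Omega'+\sigma_2W'$. Let $A^0$ be its coefficients. Then \eqref{eq:E1} and \eqref{eq:E2} give
\begin{equation}\label{eq:ode}
 \varphi\xi'+b\xi-(F^2/s+e)\eta=Ff_0+f_1,\qquad (\varphi\eta)'-b\eta-\kappa\xi=f_2,
\end{equation}
where the components of $f=(f_0,f_1,f_2)$ are linear combinations, with bounded coefficients, of the components of the $k$-th Fourier coefficient of $(A-A^0)\cdot V$. For $f=0$, this is Newcomb's equation~\cite{Newcomb60} written as a system.

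A \emph{resonance} is a zero of $\varphi$. Since $T>0$, we have $|\varphi|+|\varphi'|\ge C^{-1}$ on $[r_a/2,6]$. At a resonance, $\hat k$ is parallel to $(W,-\Omega)$. For the unnormalized vector $(W,-\Omega)$ one finds $\varphi'=T$, $b=J_0W+J_1^2$, $\varphi'-b=-2\Omega W$ and $\kappa=(W^2+J_1^2)/s$. By homogeneity,
\begin{equation}\label{eq:det}
 b(\varphi'-b)-\kappa e=-\mu\,\varphi'^2\qquad\text{at every resonance.}
\end{equation}
Thus a resonance is a regular singular point of \eqref{eq:ode}, and its exponents are the roots of $\nu(\nu+1)=\mu$.

\subsection{The weight}
The point $s$ is a resonance when $q:=m/n$ equals $-sW/J_1$. This function increases on $(0,r_1)$ and on $(r_1,r_+]$. It maps $[r_-,r_1)$ onto $[0,\infty)$ and $(r_1,r_+]$ onto $(-\infty,0]$. Let $-2q_0<0$ be its value at $s=2$.

If $q\notin[-2q_0,0]$, including the case $n=0\ne m$, let $\rho\in(r_-,r_+)$ be the unique resonance in that interval and put
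\[
 \ell(s,\hat k)=2(s-\rho)_+.
\]
If $q\in[-2q_0,0]$, there are two resonances $\rho_-\in[2,r_-]$ and $\rho\in(r_1,r_+]$, and we put
\[
 \ell(s,\hat k)=2\min\big\{(s-\rho_-)_+,\ 6\min\{1,2+q/q_0\}+(s-\rho)_+\big\}.
\]
The two definitions match at $q=-2q_0$ and at $q=0$. The weight is
\[
 \Phi(s,k)=|k|\big(\ell(s,\hat k)+\tfrac12(r_b-s)_+\big).
\]
It has the following properties.
\begin{enumerate}[label=\textup{(W\arabic*)}]
\item $|\Phi(s,k)-\Phi(s,k')|\le L|k-k'|$ for an absolute constant $L$, and $\Phi(r_b,k)=0$.
\item The function $\Phi/|k|$ is piecewise linear in $s$. Its slope is $-1/2$ for $s<r_b$, $0$ on $(r_b,2)$, and $0$ or $2$ for $s>2$. The slope jumps up to $2$ only at resonances, and it equals $2$ on a fixed interval ending at $r_+$.
\end{enumerate}

Let $d=d(s)=(s-r_a)/N$. For $j_0\le j\le j_0+9$, with $j_0$ chosen below, define
\[
 |V|_{j,k}=\sup_{r_a<s\le r_+}(s-r_a)^{j_0+10}e^{-\Phi(s,k)}\sum_{i\le j}d^{\,i-j}|\pd_s^iV(s)|.
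\]
For a single mode, $\|V\|_*^2=\int_{r_a}^{r_b}s^3|V|^2ds$. Given $n_0\in(0,1]$, we put $\pi_k(V)=|\eta(r_b)|$ if $|m|=1$ and $|n|\le n_0$, and $\pi_k(V)=0$ otherwise.

\begin{proposition}\label{prop:model}
One can choose $r_a$ and $j_0$ so that, for each $n_0$, there is a constant $C$ with the following property. For all $k\in\ZZ\times\RR$, every $C^j$ solution of \eqref{eq:ode} with $|V|_{j,k}<\infty$ satisfies
\begin{align}
 |V|_{j,k}&\le C\big(|f|_{j,k}+\|V\|_*\big),\label{eq:M1}\\
 N|V(r_b)|&\le\tau\|V\|_*+C\big(|f|_{j,k}+\pi_k(V)\big).\label{eq:M2}
\end{align}
\end{proposition}

\begin{proof}
The radius $r_a$ is chosen in part 2 by a computation that does not involve $j_0$.

\step{1. Local regularity.}
We claim that, for a small constant $c_1\le1/10$ and all $s$,
\begin{equation}\label{eq:local}
 \sum_{i\le j}d^{\,i}|\pd_s^iV(s)|\le\frac Cd\int_{I_s}|V|+C\sup_{I_s}\sum_{i\le j}d^{\,i}|\pd_s^if|,
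\end{equation}
where $d=d(s)$ and $I_s=[s-2c_1d,s+2c_1d]\cap I$. We rescale the variable by $d$.

Suppose that no resonance lies within $c_1d$ of $s$. Then $|\varphi|\ge d/C$ within $c_1d/2$ of $s$. There $(\xi,\eta,F\eta)$ solves a regular system whose rescaled coefficients are bounded in $C^j$, and \eqref{eq:local} follows.

Suppose instead that $\rho$ is such a resonance. Since $W(r_+)=0$, we have $F(r_+)=mJ_1(r_+)$ with $m\in\ZZ$. So a resonance either equals $r_+$ or lies at distance at least $1/(CN)$ from it. If $c_1$ is small, this gives $\rho\in I$. In the variable $t=(s'-\rho)/d$, with $|t|\le c_1$ and $s'\in I$, the vector $Y=(\xi,\eta)$ solves
\begin{equation}\label{eq:fuchs}
 tY'=M(t)Y+G.
\end{equation}
Here $M$ is bounded in $C^j$, $|M|\le M_0$ for a constant $M_0\ge1$ depending only on $r_a$, and $\|G\|_{C^j}$ is bounded by the last term in \eqref{eq:local}. We fix an integer $j_0\ge M_0+3$. Differentiating $j$ times gives
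\[
 tY^{(j+1)}=(M-j)Y^{(j)}+R,\qquad |R|\le C\big(\|Y\|_{C^{j-1}}+\|G\|_{C^j}\big).
\]
Thus $(t|Y^{(j)}|)'\le|R|$ for $t>0$, and similarly for $t<0$. Hence $|Y^{(j)}|\le\sup|R|$, and interpolation proves \eqref{eq:local}.

We also record a consequence of Gronwall's inequality: a solution of \eqref{eq:fuchs} with $G=0$ that is $o(|t|^{j-1})$ vanishes. Hence a homogeneous $C^{j-1}$ solution that vanishes on one side of a resonance vanishes on both sides. If it is nonzero, its order of vanishing $i$ is an exponent, so $\mu=i(i+1)$. The space of such solutions has dimension at most one.

\step{2. Homogeneous solutions and the choice of $r_a$.}
Let $V$ be a $C^{j-1}$ solution of \eqref{eq:ode} on $(r_a,r_+]$ with $f=0$. If $\hat k_2\ne0$, there is a resonance in $[r_-,r_+]\setminus\{r_1\}$. There $0\ne\mu<1$ by Lemma~\ref{lem:profile}, so $V=0$.

If $k=(m,0)$ with $m\ne0$, eliminating $\xi$ gives
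\begin{equation}\label{eq:n0}
 (sJ_1^2\eta')'=(m^2-1)J_1^2\eta/s.
\end{equation}
For $|m|=1$, regularity at $r_1$ forces $\eta$ to be constant. This is the translation mode.

Let $|m|\ge2$ and $V\ne0$. We may normalize $\eta(r_1)=1$, and then \eqref{eq:n0} shows that $\eta$ is positive and decreasing on $(r_a,r_1)$. In the variable $x=\log(r_b/s)\ge0$, the function $v=J_1\eta$ satisfies
\[
 v_{xx}=(m^2-s^2)v\ge\nu^2v,\qquad \nu=\sqrt{m^2-1}\ge\sqrt3,\qquad v_x\ge-v.
\]
The last inequality uses $sJ_1'\le J_1$. Consequently $v(x)\ge C^{-1}\big(v(0)+|v_x(0)|/\nu\big)e^{\nu x}$ for $x\ge\log2$. Integrating over $r_a<s<2r_a$, we get
\[
 N|V(r_b)|\le C(r_b)\,|m|^3\,r_a^{-1}(2r_a/r_b)^\nu\,\|V\|_*.
\]
As $r_a\to0$, the coefficient tends to zero uniformly in $|m|\ge2$. We fix $r_a$ so that it is less than $\tau$.

\step{3. High frequencies.}
We show that there is no sequence of solutions with
\begin{equation}\label{eq:seq}
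 |V_l|_{j,k_l}=1,\qquad |f_l|_{j,k_l}\to0,
\end{equation}
such that $|k_l|\to\infty$ and $\|V_l\|_*$ is bounded.

By \eqref{eq:local}, the points $s\le(r_a+r_b)/2$ contribute at most
\[
 CN^{j+1}e^{-|k|/C}\|V_l\|_*+C|f_l|_{j,k_l}
\]
to the norm, and this tends to zero. Using \eqref{eq:local} again, we find points $s_l$, bounded away from $r_a$, such that
\[
 \tilde V_l(t)=N^je^{-\Phi(s_l,k_l)}V_l(s_l+t/N)
\]
satisfies $|\tilde V_l(0)|\ge1/C$. Along a subsequence, $s_l$ and $\hat k_l$ converge, and $\tilde V_l$ converges in $C^{j-1}_{\rm loc}$ to some $\tilde V\ne0$. The limit is defined on $\RR$, or on a half-line $t\le t_+$ if $N(r_+-s_l)$ is bounded. It satisfies $|\tilde V|\le Ce^{\Phi_\infty}$, where $\Phi_\infty$ is the piecewise linear limit of the rescaled weights.

Below, the coefficients are frozen at the limit of $(s_l,\hat k_l)$, and $\lambda^2=\kappa/s=\hat k_1^2/s^2+\hat k_2^2$ with $\lambda>0$. By (W2), the slope $-1/2$ occurs in $\Phi_\infty$ only if $\lambda\ge1$, and the slope $2$ only if $\lambda\le1$. In particular, all the slopes exceed $-\lambda$. As $t\to-\infty$, the limit of $(\xi,F\eta)$ solves a system whose matrix tends to a constant one with eigenvalues $\pm\lambda$. There are three cases.

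On a half-line, $\Phi_\infty$ has slope $2>\lambda$. No nonzero solution decays this fast as $t\to-\infty$, so $\tilde V=0$.

On the line with $|F(s_l)|\to\infty$, the limit satisfies $\eta=0$ and $\xi''=\lambda^2\xi$, and $\xi$ determines $\tilde V$. The solution $e^{-\lambda t}$ grows too fast at $-\infty$. The solution $e^{\lambda t}$ is compatible with the bound only if the slope of $\Phi_\infty$ jumps up to $2$ somewhere. By (W2) this requires a resonance at distance $O(1/N)$ from $s_l$, and there is none. So $\tilde V=0$.

On the line with $F(s_l)$ bounded, we translate $t$ so that $F$ converges to $\varphi't$. The limit system is
\[
 \varphi't\xi'+b\xi=(\varphi'^2t^2/s+e)\eta,\qquad (\varphi't\eta)'-b\eta=\kappa\xi.
\]
By \eqref{eq:det}, it reduces to $(t^2\eta')'=(\lambda^2t^2+\mu)\eta$. By part 1, a nonzero $C^{j-1}$ solution requires $\mu=i(i+1)$, and it is then a multiple of the modified spherical Bessel function of order $i$ evaluated at $\lambda t$. So $|t\eta|$ grows like $e^{\lambda|t|}$ as $t\to-\infty$, which is too fast. Again $\tilde V=0$, and we have reached a contradiction in every case.

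\step{4. Conclusion.}
If \eqref{eq:M1} fails, there is a sequence \eqref{eq:seq} with $\|V_l\|_*\to0$. By part 3, $k_l$ is bounded. By \eqref{eq:local}, a subsequence converges to a nonzero homogeneous solution that vanishes on $(r_a,r_b)$. This contradicts part 1.

If \eqref{eq:M2} fails, there is a sequence \eqref{eq:seq} with $\pi_{k_l}(V_l)\to0$ and $\tau\|V_l\|_*<N|V_l(r_b)|\le C$. Again $k_l$ is bounded, and $\|V_l\|_*\ge1/C$ by \eqref{eq:M1}. A limit is a homogeneous solution with $V(r_b)\ne0$ and $N|V(r_b)|\ge\tau\|V\|_*$. By part 2, it must be a translation mode, so $k_l\to(\pm1,0)$. But then $\pi_{k_l}(V_l)\to0$ gives $\eta=0$, and hence $V=0$.
\end{proof}

\subsection{Summing the modes}
For a Fourier series in the angles, let $\|V\|_j^2=\sum_k|V_k|_{j,k}^2$. By (W1), the Leibniz rule and Young's inequality,
\begin{equation}\label{eq:mult}
 \|A\cdot V\|_j\le C[A]\,\|V\|_j,\qquad [A]=\sum_ke^{L|k|}(1+|k|)^{j_0+9}\|A_k\|_{C^{j_0+9}(I)}.
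\end{equation}
Also, $\|\pd_sV\|_j\le\|V\|_{j+1}$. Let $A^*$ be the coefficients of $u_*$, which do not depend on $\zeta$. By Lemma~\ref{lem:coord}(iii),
\begin{equation}\label{eq:small}
 [A^*-A^0]\le C\ep,\qquad [A-A^*]\to0\quad\text{as }\delta\to0\text{ with }\ep\text{ fixed}.
\end{equation}

\section{Local rigidity}\label{sec:rigid}

We can now prove the following form of Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:precise}
For every sufficiently small $\ep>0$, the flow $u_*$ given by \eqref{eq:ustar} and Proposition~\ref{prop:ref} has the following property. There is $\delta>0$ such that, for every admissible pair $(u,S)$, the flow $u$ is invariant under the rotations about a principal axis of inertia of the invariant solid torus $\cT_b$.
\end{theorem}

Proposition~\ref{prop:model} leaves the modes with $|m|=1$ and small $n$ uncontrolled. We first analyze them for $u_*$.

\subsection{The long waves}
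A \emph{long wave} is a slow solution $U$ whose terms have finite norm $\|\cdot\|_{j_0+8}$. We write
\[
 \tn U_j=\|V\|_j+\|U\|_c,\qquad \Pi U(\zeta)=\big(\av{e^{-i\theta}\eta},\av{e^{i\theta}\eta}\big)\big|_{s=r_b}\in\CC^2.
\]
The norm of the restriction $V$ is computed with $k=(m,0)$. By (W1), using $k=(m,n)$ with $|n|\le1$ gives an equivalent norm.

The modes of the Killing fields are long waves. The vertical translation gives one with frequency $n=0$. Complex combinations of the horizontal translations and the tilts give two with $n=\ep$ and two with $n=-\ep$. These five are linearly independent, since only the rotation about the vertical axis is tangent to the level sets of $S_*$.

\begin{lemma}\label{lem:long}
There is $n_0\in(0,r_b]$ such that the following holds for small $\ep$. Let $U=e^{in\zeta}V$ be a long wave with $n\in\ep\ZZ$ and $|n|\le n_0$. If $n\ne0$, then $U$ is a complex combination of Killing modes. If $n=0$, then $\tn U_{j_0}\le C|\Pi U|$.
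\end{lemma}

\begin{proof}
\step{An estimate on one cross-section.}
Let $U$ be any long wave, let $|n|\le r_b$, and put $U'=(\pd_\zeta-in)U$. We claim that, for $j_0\le j\le j_0+7$,
\begin{equation}\label{eq:chain}
 \tn U_j\le C\big(\tn{U'}_{j+1}+|\Pi U(0)|\big).
\end{equation}
At $\zeta=0$ we have $\pd_\zeta U=inV+V'$. Let $\pd_\theta^{-1}$ be the primitive with zero mean. Define $\tilde V$ by subtracting $\pd_\theta^{-1}\xi_1'$ from the second component of $V$ and $\omega^2\eta'$ from the fourth. Here primes mark the quantities associated with $U'$. Then $e^{in\zeta}\tilde V$ satisfies \eqref{eq:E3}, and its fourth component is the image of the third under $D$.

The remaining terms produced by $V'$ are $\omega^2A_0^*\cdot V'$ and $\omega^2\pd_s\pd_\theta^{-1}\xi_1'$ in \eqref{eq:E1}, a correction $\pd_\theta^{-1}(Y^2)'$ to $Y^1$ in \eqref{eq:E2}, and the terms $A^*\cdot(V-\tilde V)$. So the modes of $e^{in\zeta}\tilde V$ solve \eqref{eq:ode}, and by \eqref{eq:mult} and \eqref{eq:small},
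\[
 \|f\|_j\le C\ep\|V\|_j+C\|V'\|_{j+1}.
\]
Moreover, $\|V-\tilde V\|_*\le C\|U'\|_c$. We apply Proposition~\ref{prop:model}, with $1$ in place of $n_0$, and sum over $m$. By Lemma~\ref{lem:section} and $\tau C_0=1/2$, the term $\tau\|V\|_*$ in \eqref{eq:M2} can be absorbed. Then \eqref{eq:M1} gives \eqref{eq:chain}, once the term $C\ep\|V\|_j$ is absorbed as well.

Taking $U'=0$ proves the assertion for $n=0$.

\step{Seven solutions give a cubic displacement.}
Suppose that the first assertion fails for every $n_0$. Then, along a sequence $\ep\to0$, there are long waves with frequencies $n\to0$, $n\ne0$, that are not combinations of Killing modes. Together with their complex conjugates and the Killing modes, they give seven independent long waves, whose frequencies $n_1,\dots,n_7$ tend to zero.

Choose a nonzero combination $U_7$ of these such that $\Pi U_7(\zeta)=O(\zeta^3)$ at $\zeta=0$. This imposes six linear conditions. Define
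\[
 U_{l-1}=(\pd_\zeta-in_l)U_l,\qquad l=7,\dots,1.
\]
Then $U_0=0$, and $\Pi U_l(0)=0$ for $l=5,6,7$. By \eqref{eq:chain} and induction,
\[
 \tn{U_l}_{j_0+8-l}\le C\max_{l'\le4}|\Pi U_{l'}(0)|.
\]
The maximum is positive, since otherwise all the $U_l$ vanish at $\zeta=0$ and $U_7=0$. We normalize it to be one.

Along a subsequence, the angular modes $m=\pm1$ of the restrictions of $U_l$ to $\zeta=0$ converge in $C^{j_0}_{\rm loc}((r_a,r_+])$. Choose the sign of $m$ so that one of the limits $V_1,\dots,V_4$ is nonzero, and let $V_{l_0}$ be the first nonzero limit. For this value of $m$, write the system of the column as $\mathcal P_0V+\mathcal P_1\pd_\zeta V=0$, including the equation that defines the fourth component. By \eqref{eq:small},
\[
 \mathcal P_0V_l+\mathcal P_1V_{l-1}=0.
\]
Since $l_0+3\le7$, the polynomial
\[
 V(n)=\sum_{l=0}^3(in)^lV_{l_0+l}
\]
solves the homogeneous system for $k=(m,n)$ with an error $O(n^4)$, locally in $C^1$.

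\step{The resonance condition.}
The term $V_{l_0}$ is a nonzero homogeneous solution for $k=(\pm1,0)$, so its component $\eta$ is a nonzero constant. For small $n$, the mode $(m,n)$ has a resonance $\rho(n)$ near $r_1$, given by $mJ_1=-nsW$. Since $W(r_1)\ne0$, $|J_1(\rho(n))|$ is comparable to $|n|$. At this point \eqref{eq:ode} reads
\[
 b\xi-e\eta=O(n^4),\qquad (\varphi'-b)\eta-\kappa\xi=O(n^4).
\]
By \eqref{eq:det}, $\mu(\rho(n))\,\eta=O(n^4)$. But $\eta$ stays away from zero, and $|\mu(\rho(n))|$ is comparable to $|n|^3$ because $\mu=2\beta J_1^3/(sT^2)$. This is a contradiction.
\end{proof}

\subsection{The axis of symmetry}

\begin{proof}[Proof of Theorem~\ref{thm:precise}]
Fix $n_0$ as in Lemma~\ref{lem:long}, then $\ep\le n_0$ small, and put $j=j_0+9$.

\step{Reduction to finitely many modes.}
Let $V$ be the mode of a Killing field $K$ for an admissible pair, and let $\pi(V)^2=\sum_k\pi_k(V_k)^2$. This sum has finitely many terms. The Fourier coefficients of $V$ solve \eqref{eq:ode} with $\|f\|_j\le C[A-A^0]\,\|V\|_j$. Summing \eqref{eq:M2} and using Lemma~\ref{lem:core}, we get
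\[
 \|V(r_b)\|_{H^1}\le\tfrac12\|V(r_b)\|_{H^1}+C\big(\|f\|_j+\pi(V)\big).
\]
We combine this with \eqref{eq:M1} and Lemma~\ref{lem:core}, and absorb $\|f\|_j$ by \eqref{eq:small}. The result is
\begin{equation}\label{eq:final}
 \|V\|_j+\|w\|_{L^2(\cT_b)}+\|KS\|_{L^2(\cT_b)}\le C\pi(V).
\end{equation}

\step{The choice of the Killing field.}
Suppose that the theorem fails for admissible pairs $(u_l,S_l)$ with $\delta_l\to0$. Choose Cartesian coordinates $X$ whose origin is the centroid of the corresponding solid torus $\cT_b$, and whose third axis is the principal axis of inertia close to the vertical. The associated moment of inertia is simple for $u_*$, so these coordinates can be chosen to converge to the original ones. Let $K_l$ generate the rotations about the third axis, and let $V_l$ be its mode. For the seven functions
\[
 G=1,\quad X_3,\quad X_1^2+X_2^2,\quad X_1,\quad X_2,\quad X_1X_3,\quad X_2X_3,
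\]
we have $\int_{\cT_b}K_l\cdot\nabla G=0$. Indeed, the first three are invariant, and the other four conditions define the centroid and the principal axis. By the divergence theorem,
\begin{equation}\label{eq:moments}
 \int_{\{s=r_b\}}G\,\eta\,h\,d\theta\,d\zeta=0.
\end{equation}

If $V_l$ vanished on the shell $s\in I$, then $[K_l,u_l]$ would vanish there, and hence in $\cT$ by analyticity. So $V_l\ne0$, and by \eqref{eq:final} we may rescale $K_l$ so that $\pi(V_l)=1$.

\step{The limit.}
By \eqref{eq:final}, along a subsequence each Fourier coefficient of $V_l$ converges in $C^{j-1}_{\rm loc}((r_a,r_+])$. Also, $V_l$ converges weakly in $L^2$ on compact subsets of $\{0<s\le r_b\}$, and its trace on $s=r_b$ converges weakly in $L^2$. By Lemma~\ref{lem:coord}(ii), \eqref{eq:mult} and \eqref{eq:small}, the limit $V$ solves the system of $u_*$ on $0<s\le r_+$. It satisfies
\[
 \|V\|_{j-1}<\infty,\qquad w\in L^2(\cT_b),\qquad\pi(V)=1,
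\]
as well as \eqref{eq:moments}. The coefficients of $u_*$ do not depend on $\zeta$, so each toroidal harmonic $V^{(n)}$ of $V$ with $|n|\le n_0$ is a long wave.

By Lemma~\ref{lem:long}, these harmonics vanish unless $n=0$ or $n=\pm\ep$, and $V^{(\ep)}+V^{(-\ep)}$ is the mode of a combination $K$ of horizontal translations and tilts. The last four functions $G$ have toroidal frequency $\pm\ep$, so \eqref{eq:moments} gives $\int_{\cT_b}K\cdot\nabla G=0$ for them. The functions $X_1$ and $X_2$ show that $K$ has no translational part. Since $\int_{\cT_b}X_3^2\ne\int_{\cT_b}X_1^2$, the functions $X_1X_3$ and $X_2X_3$ then give $K=0$.

The first three functions $G$ involve only $V^{(0)}$. On $s=r_b$ we have $h=r_b+O(\ep)$ and
\[
 X_3=r_b\sin\theta+O(\ep),\qquad \tfrac\ep2\big(X_1^2+X_2^2-\ep^{-2}\big)=r_b\cos\theta+O(\ep).
\]
Thus \eqref{eq:moments} and Lemma~\ref{lem:long} give
\[
 |\Pi V^{(0)}|\le C\ep\,\tn{V^{(0)}}_{j_0}\le C\ep\,|\Pi V^{(0)}|.
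\]
For small $\ep$, it follows that $\Pi V^{(0)}=0$. Hence $\pi(V)=0$, which is a contradiction. This proves Theorem~\ref{thm:precise}, and fixing one value of $\ep$ gives Theorem~\ref{thm:main}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADK} A. Avila, J. De Simoi and V. Kaloshin, An integrable deformation of an ellipse of small eccentricity is an ellipse, Ann. of Math. 184 (2016), 527--558.

\bibitem{BFKK} I. B. Bernstein, E. A. Frieman, M. D. Kruskal and R. M. Kulsrud, An energy principle for hydromagnetic stability problems, Proc. Roy. Soc. London A 244 (1958), 17--40.

\bibitem{CDG} P. Constantin, T. D. Drivas and D. Ginsberg, Flexibility and rigidity in steady fluid motion, Comm. Math. Phys. 385 (2021), 521--563.

\bibitem{CLV} P. Constantin, J. La and V. Vicol, Remarks on a paper by Gavrilov: Grad--Shafranov equations, steady solutions of the three dimensional incompressible Euler equations with compactly supported velocities, and applications, Geom. Funct. Anal. 29 (2019), 1773--1793.

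\bibitem{DZW} X. Dai, H. Zhang and T. Wu, Local nonlinear rigidity of quasi-axisymmetric magnetohydrostatic equilibria near a circular axis, arXiv:2612.03976.

\bibitem{DEG} T. D. Drivas, T. M. Elgindi and D. Ginsberg, On the existence of fibered three-dimensional perfect fluid equilibria without continuous Euclidean symmetry, preprint (2025).

\bibitem{EF} A. Enciso and A. J. Fern\'andez, A new approach to compactly supported stationary Euler flows, arXiv:2610.37251.

\bibitem{EFRS} A. Enciso, A. J. Fern\'andez, D. Ruiz and P. Sicbaldi, A Schiffer-type problem for annuli with applications to stationary planar Euler flows, Duke Math. J. 174 (2025).

\bibitem{EPP} A. Enciso, J. Pe\~nafiel-Tom\'as and D. Peralta-Salas, Counterexamples to Grad's conjecture of any knot type, arXiv:2611.21574.

\bibitem{FMW} M. M. Fall, I. A. Minlend and T. Weth, The Schiffer problem on the cylinder and on the 2-sphere, arXiv:2303.17036.

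\bibitem{Gavrilov} A. V. Gavrilov, A steady Euler flow with compact support, Geom. Funct. Anal. 29 (2019), 190--197.

\bibitem{GSLT} J. G\'omez-Serrano, L. Liehr and M. A. Taylor, Counterexamples to Grad's conjecture, arXiv:2609.24739.

\bibitem{Grad67} H. Grad, Toroidal containment of a plasma, Phys. Fluids 10 (1967), 137--154.

\bibitem{Grad85} H. Grad, Theory and applications of the nonexistence of simple toroidal plasma equilibrium, Int. J. Fusion Energy 3 (1985), 33--46.

\bibitem{Hamada} S. Hamada, Hydromagnetic equilibria and their proper coordinates, Nucl. Fusion 2 (1962), 23--37.

\bibitem{KS} V. Kaloshin and A. Sorrentino, On the local Birkhoff conjecture for convex billiards, Ann. of Math. 188 (2018), 315--380.

\bibitem{Landreman} M. Landreman, Analytic toroidal 3D MHD equilibria and steady Euler flows with invariant surfaces, arXiv:2609.26742.

\bibitem{Lortz} D. Lortz, \"Uber die Existenz toroidaler magnetohydrostatischer Gleichgewichte ohne Rotationstransformation, Z. Angew. Math. Phys. 21 (1970), 196--211.

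\bibitem{Lundquist} S. Lundquist, Magneto-hydrostatic fields, Ark. Fys. 2 (1950), 361--365.

\bibitem{Newcomb59} W. A. Newcomb, Magnetic differential equations, Phys. Fluids 2 (1959), 362--365.

\bibitem{Newcomb60} W. A. Newcomb, Hydromagnetic stability of a diffuse linear pinch, Ann. Physics 10 (1960), 232--267.

\bibitem{NWW} D. Nilsson, E. Wahl\'en and J. Weber, Three-dimensional steady Euler flows with irrational invariant tori: non-flat walls and water waves, arXiv:2612.39691.

\bibitem{PSS} D. Peralta-Salas and R. Slobodeanu, A symmetry theorem for localizable steady solutions of the 3D Euler equations, arXiv:2606.13462.

\bibitem{PNZ} D. Pfefferl\'e, L. Noakes and Y. Zhou, Rigidity of MHD equilibria to smooth incompressible ideal motion near resonant surfaces, arXiv:1910.01767.

\bibitem{Treves} F. Tr\`eves, Basic Linear Partial Differential Equations, Academic Press, New York, 1975.

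\bibitem{Woltjer} L. Woltjer, A theorem on force-free magnetic fields, Proc. Natl. Acad. Sci. USA 44 (1958), 489--491.

\bibitem{QS1} Exactly quasisymmetric magnetohydrostatic equilibria are axisymmetric, arXiv:2612.23286.

\bibitem{QS2} Quasisymmetry rigidity theorem: from strong quasisymmetry to axisymmetry in toroidal magnetohydrostatic equilibria, arXiv:2612.27180.

\end{thebibliography}

\end{document}
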